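\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\independent}{\mbox{${}\perp\mkern-11mu\perp{}$}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ro}{\mathrm{ro}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\tv}[1]{\left\|#1\right\|_{\mathrm{TV}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{The Limits of Inference in Causal Graphical Models\\ and a Complete Criterion for Estimability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A causal graph is usually analysed as if the distribution of the observed variables were known: d-separation lists its conditional independences, and the ID algorithm lists the effects it identifies. With continuous variables, neither list describes what can be done with a sample. Shah and Peters showed that a conditional independence cannot be tested, and Robins and Ritov showed that the back-door formula cannot be estimated uniformly consistently. We determine what can be tested and estimated in every directed acyclic graph $G$. We allow hidden variables, any mixture of discrete and continuous variables, and H\"older smoothness along any chosen set of edges.

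The answer is given by a second graph $G^*$, in which each edge that is not assumed smooth leaves from a hidden copy of its tail. We prove that the model of $G^*$ is the weak closure of the model of $G$. No valid test of $G$ has power against any density in this closure, while one sequence of valid tests is consistent against everything outside it. For continuous variables without smoothness, all that can be tested is which sets of variables have a common ancestor. The best honest confidence sets for a causal effect converge exactly to its identified set in $G^*$. Under positivity, an interventional distribution can be estimated uniformly consistently if and only if the ID algorithm succeeds on $G^*$. This decides, in polynomial time, on which sets of edges it is enough to assume smoothness.
\end{abstract}

\section{Introduction}

Directed acyclic graphs (DAGs) are the common language of causal inference \cite{Pearl2009,Spirtes2000}. Two questions are asked of any proposed graph. What does it say that data could refute? If it is correct, which causal effects does it allow us to learn? The standard answers treat the observed distribution as known. The conditional independences implied by the graph are given by d-separation, and the effects determined by the observed distribution are those returned by the ID algorithm \cite{Tian2002,Shpitser2006,Huang2006}.

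For continuous variables, these answers are too optimistic. Shah and Peters \cite{Shah2020} proved that a valid test of $X\independent Y\mid Z$ has no power against any alternative, so the graph $X\leftarrow Z\to Y$ can never be refuted. Robins and Ritov \cite{Robins1997} proved that a treatment effect identified by adjusting for a continuous confounder has no uniformly consistent estimator. Both obstacles disappear under suitable smoothness assumptions. However, these are results about three variables. In a larger graph many constraints hold at once, and they might be testable jointly although not one at a time. An effect may have several identifying formulas, and smoothness could be assumed in many different places. Shah and Peters close by asking how the attainable power depends on the restriction placed on the null. The same question arises for estimation.

In this paper we determine when testing and estimation are possible for an arbitrary DAG $G$ and an arbitrary choice of edges along which smoothness is assumed. Everything follows from one principle: \emph{along an edge that is not assumed smooth, a continuous variable must be treated as hidden, even if it is observed without error}. Applying this rule to every edge gives a new DAG $G^*$. Our first main result is that what can be inferred from $G$ with finite-sample guarantees is exactly what $G^*$ implies about the population. This holds for tests of the graph (Theorem~\ref{thm:test}) and for confidence sets for causal effects (Theorem~\ref{thm:conf}). It rests on the fact that the weak closure of a causal graphical model is again a causal graphical model (Theorem~\ref{thm:closure}).

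For example, suppose all variables are continuous and no smoothness is assumed. Then a graph is untestable exactly when one vertex is an ancestor of all the observed ones. Otherwise, its testable implications are those of a network of independent hidden sources. These include inequalities of the type studied in connection with Bell's theorem, even when $G$ has no hidden variables.

Our second main result (Theorem~\ref{thm:id}) is a complete graphical criterion for estimation. If the ID algorithm succeeds on $G^*$, the interventional distribution can be estimated uniformly at a polynomial rate. If it fails, the minimax risk does not tend to zero. The familiar observation that it suffices to model either the propensity score or the outcome regression is the three-vertex case.

Sections~\ref{sec:models} and \ref{sec:testing} set up the problem, and Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:nfl} treats testing and Section~\ref{sec:effects} treats causal effects. Section~\ref{sec:examples} works through examples, and Section~\ref{sec:discussion} notes some limitations. The appendices contain the proofs.

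\subsection{Causal graphical models}\label{sec:models}

Let $G$ be a DAG on $V=\{1,\dots,N\}$, numbered so that parents precede their children. The vertices in a non-empty set $O\subseteq V$ are observed, and the others are hidden. An observed vertex is either \emph{discrete}, with state space $\X_v=\{0,1/\kappa_v,\dots,1-1/\kappa_v\}$ for an integer $\kappa_v\ge2$, or \emph{continuous}, with $\X_v=[0,1]^{d_v}$. A variable in $\R^{d_v}$ can first be mapped to the cube. For hidden $v$, let $\X_v$ be a single point. Write $\lambda_v$ for the uniform distribution on $\X_v$ and $\lambda$ for the product of these on $\X=\prod_v\X_v$. Let $\mathcal{E}_0$ be the set of distributions that have a density with respect to $\lambda$.

Every edge is labelled \emph{smooth} or \emph{rough}. Edges leaving hidden vertices are rough, and edges leaving discrete vertices are smooth. Edges leaving continuous vertices may be labelled in any way, and these labels express the analyst's assumptions. Let $\sm(v)$ and $\ro(v)$ be the parents of $v$ along smooth and rough edges. For $s,s'\in\X_{\sm(v)}$, write $s\sim s'$ if their discrete coordinates agree. We fix a modulus $\omega(t)=Lt^\beta$, with $L>0$ and $\beta\in(0,1]$. We also fix constants $\eta_v\in[0,1)$, equal to zero for hidden $v$.

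A \emph{system} $\M$ gives each vertex a state
\[
W_v=(X_v,H_v)\in\mathcal{W}_v=\X_v\times\mathcal{H}_v,
\]
where $\mathcal{H}_v$ is any non-empty standard Borel space. Only $X=(X_v)_{v\in O}$ is recorded, and we write $P_\M$ for its law. The states are drawn in order from Markov kernels,
\[
W_v\sim K_v(\,\cdot\mid W_{\ro(v)},X_{\sm(v)}).
\]
So a rough edge carries the whole state of its tail, and a smooth edge carries only the recorded part. We require the following for all $v$, $w$ and $s$.
\begin{itemize}
\item[(A1)] $\tv{K_v(\cdot\mid w,s)-K_v(\cdot\mid w,s')}\le\omega(\|s-s'\|_\infty)$ whenever $s\sim s'$.
\item[(A2)] $K_v(\cdot\mid w,s)\ge\eta_v\nu_v$, where $\nu_v$ is a distribution on $\mathcal{W}_v$ that does not depend on $(w,s)$ and has first marginal $\lambda_v$.
\end{itemize}
A system is \emph{ordinary} if $\mathcal{H}_v$ is a single point for every observed $v$, and $P_\M\in\mathcal{E}_0$. The ordinary systems are the usual causal Bayesian networks on $G$, and they form our statistical model. General systems serve to describe the answer. We write
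\[
\mathcal{P}=\{P_\M:\M\text{ is an ordinary system}\},\qquad \mathcal{P}^*=\{P_\M:\M\text{ is a system}\}.
\]

Condition (A1) says that the regression of any $[0,1]$-valued function of a variable on its parents is H\"older in the continuous smooth parents. It places no restriction on discrete or rough parents. For an ordinary system, (A2) is a positivity condition, and for a binary treatment it is the usual assumption of overlap. We call the setting \emph{unrestricted} if all $\eta_v$ are zero and all edges leaving continuous vertices are rough. Then (A1) and (A2) are vacuous, and $\mathcal{P}$ is the full nonparametric model of $G$.

For $B\subseteq O$, the intervention $\mathrm{do}(x_B)$ runs the system with each smooth edge leaving $u\in B$ carrying $x_u$ in place of $X_u$. Fix a treatment set $A\subseteq O$ whose outgoing edges are all smooth, such as any set of discrete vertices. For such a set this is the usual notion of intervention. Fix also a value $a\in\X_A$, a non-empty outcome set $Y\subseteq O\setminus A$ and a bounded function $h$ on $\X_Y$, which is continuous unless stated otherwise. The effect of interest is
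\[
\theta(\M)=\E_\M\{h(X_Y)\mid\mathrm{do}(a)\}.
\]

\subsection{Statistical hypothesis testing and estimation}\label{sec:testing}

We observe $n$ i.i.d.\ copies of $X$, and all procedures may be randomised. Fix $\alpha\in(0,1)$. A test $\psi_n$ of $G$ is \emph{valid} if $\sup_{P\in\mathcal{P}}\pr_P(\psi_n=1)\le\alpha$. It \emph{has power} against $Q$ if $\pr_Q(\psi_n=1)>\alpha$. A sequence of tests is \emph{consistent} against $Q$ if this probability tends to one. We call $G$ \emph{untestable} if no valid test, at any sample size, has power against any $Q\in\mathcal{E}_0$.

A confidence set $C_n$ is a random closed subset of $\R$. It is \emph{honest} if $\pr_\M\{\theta(\M)\in C_n\}\ge1-\alpha$ for every ordinary $\M$. The minimax risk of estimation is
\[
\mathcal{R}_n(h)=\inf_{\hat\theta_n}\ \sup_{\M\text{ ordinary}}\E_\M|\hat\theta_n-\theta(\M)|.
\]
A uniformly consistent estimator exists exactly when $\mathcal{R}_n(h)\to0$.

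\subsection{Related work}\label{sec:related}

\paragraph{Hardness of testing.}
The idea of hiding one variable in the low-order digits of another, and then averaging over many such embeddings, is due to Shah and Peters \cite{Shah2020}. Neykov, Balakrishnan and Wasserman \cite{Neykov2021} showed that conditionally independent laws are dense in the Wasserstein metric. Kim et al.\ \cite{Kim2022} related hardness to the absence of collisions in the sample. Boeken et al.\ \cite{Boeken2026} characterise testability by finite-precision tests in terms of the weak topology. They also show that a conditional independence is weakly closed when one of the two conditional laws is equicontinuous. Sutherland \cite{Sutherland2026} rules out tests of conditional independence that have pointwise asymptotic level and are consistent against all alternatives. The hardness results in these papers concern a single conditional independence. For the instrumental variable graph with a continuous treatment, Gunsilius \cite{Gunsilius2021} proved Pearl's conjecture that there are no constraints at all. We are not aware of an earlier description of the weak closure, or of the detectable alternatives, for a general DAG.

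\paragraph{Identification and estimability.}
The gap between identification and estimation found in \cite{Robins1997} is discussed by Aronow et al.\ \cite{Aronow2021}. Maclaren and Nicholson \cite{Maclaren2019} relate it to ill-posedness; see also \cite{Bellot2026}. To our knowledge, no complete graphical criterion for estimability has been given. Our proof uses the factorisation of Tian and Pearl \cite{Tian2002} and a continuous version of the parity construction of Shpitser and Pearl \cite{Shpitser2006}. The failure of uniform consistency in \cite{Robins2003} has a different cause, namely near-violations of faithfulness when the graph is unknown.

\paragraph{Networks of hidden sources.}
Steudel and Ay \cite{Steudel2015} showed how common ancestors can be inferred from observed dependence. Fritz \cite{Fritz2012,Fritz2016} studied networks of independent hidden sources, and networks whose edges carry hidden information. With finitely many outcomes such models are closed \cite{Rosset2018}, and they are characterised by the inflation hierarchy \cite{Navascues2020}. Our compactness argument copies the sources as inflation does. It then passes to a limit through exchangeable arrays, as in the theory of graph limits \cite{Diaconis2008}.

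\subsection{Notation}

We write $\tv{P-Q}=\sup_E|P(E)-Q(E)|$, and $d$ for the total dimension of the continuous vertices. A \emph{cell of level $m$} is a dyadic cube of side $2^{-m}$ for a continuous vertex, a single point for any other vertex, and a product of such sets for several vertices. Boundaries are assigned so that the cells form nested partitions. Let $\|P-Q\|_m$ be the total variation distance between the induced laws on cells of level $m$. Let $\osc_m(h)$ be the largest oscillation of $h$ on such a cell.

\section{No-free-lunch in Causal Graphical Models}\label{sec:nfl}

Define a DAG $G^*$ with observed vertices $O$ and one hidden vertex $v'$ for each $v\in V$. Its edges are
\[
v'\to v\ \text{ for }v\in O,\qquad u'\to v'\ \text{ for }u\in\ro(v),\qquad u\to v'\ \text{ for }u\in\sm(v).
\]
Placing $W_v$ at $v'$ turns a system into a Bayesian network on $G^*$. Conversely, a Bayesian network on $G^*$ gives kernels $K_v$, with $H_v$ the variable at $v'$. Thus $\mathcal{P}^*$ is the model of $G^*$ subject to (A1) and (A2). In the unrestricted setting it is the full hidden variable model of $G^*$.

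\begin{theorem}[Closure]\label{thm:closure}
Give the distributions on $\X$ the weak topology. The set
\[
\mathcal{J}=\{(P_\M,\theta(\M)):\M\text{ is a system}\}
\]
is compact, and the pairs arising from ordinary systems are dense in it. In particular, $\mathcal{P}^*$ is the weak closure of $\mathcal{P}$.
\end{theorem}

The constants $L$, $\beta$ and $\eta_v$ are the same in the model and in its closure. The next result shows that the closure is also the exact boundary for testing.

\begin{theorem}[No-free-lunch and its converse]\label{thm:test}\leavevmode
\begin{enumerate}[(i)]
\item Let $Q\in\mathcal{P}^*\cap\mathcal{E}_0$. For every $n$ and every test $\psi_n$,
\[
\pr_Q(\psi_n=1)\le\sup_{P\in\mathcal{P}}\pr_P(\psi_n=1).
\]
\item There are tests $\psi_n$, valid for every $n$, such that $\pr_Q(\psi_n=0)\to0$ exponentially fast for each $Q\notin\mathcal{P}^*$.
\end{enumerate}
\end{theorem}

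For the unrestricted graph $X\leftarrow Z\to Y$, the vertex $Z$ can draw the whole triple and pass it on. So $\mathcal{P}^*$ contains every distribution, and (i) gives the theorem of Shah and Peters. Since the inequality in (i) holds at every $n$, asking only for uniformly asymptotic level does not help.

\begin{remark}
Part (i) does not follow from weak density alone. The densities supported in a fixed dense open set of measure $1/2$ are weakly dense, yet they form a testable hypothesis.

Part (i) is unaffected if $\mathcal{P}$ is replaced by a subset that is dense in total variation. In the unrestricted setting with no hidden vertices, we may therefore require the null densities to be positive and infinitely differentiable. We may instead require them to be faithful to $G$: approximate the conditional densities by ones that are constant on cells, and apply \cite{Meek1995}.
\end{remark}

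\subsection{Testable implications}

The first consequence replaces the d-separation rule by one that is correct for samples.

\begin{corollary}\label{cor:dsep}
Suppose all $\eta_v$ are zero, and let $B,C,S\subseteq O$ be disjoint. There is a sequence of valid tests of $G$ that is consistent against every $Q\in\mathcal{E}_0$ violating $X_B\independent X_C\mid X_S$ if and only if $S$ d-separates $B$ and $C$ in $G^*$.
\end{corollary}

For $X\leftarrow Z\to Y$, smoothness of either edge is enough. For $X\to Z\to Y$, the second edge must be smooth, and smoothness of the first cannot replace it.

Next, let $\mathcal{K}(G)$ be the family of non-empty sets $B\subseteq O$ whose elements have a common ancestor in $G$. Each vertex counts as its own ancestor.

\begin{corollary}\label{cor:ancestors}
Consider the unrestricted setting, with all observed vertices continuous.
\begin{enumerate}[(i)]
\item $\mathcal{P}^*$ consists of the laws of vectors of the form $X_v=f_v(U_B:v\in B\in\mathcal{K}(G))$, where the $U_B$ are independent and the $f_v$ are measurable.
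\item Let $G'$ be another DAG with the same observed vertices. Some valid test of $G$ has power against some law in the model of $G'$ if and only if $\mathcal{K}(G')\not\subseteq\mathcal{K}(G)$.
\item $G$ is untestable if and only if $O\in\mathcal{K}(G)$.
\end{enumerate}
\end{corollary}

In this setting, the only claims about a graph that can be established with error control are consequences of the existence of common ancestors. With three or more variables, no adjacency can be established, because a star centred on a third variable cannot be rejected. Likewise, every connected undirected graphical model is untestable, since it contains the model of a rooted spanning tree. On the other hand, there is more to test than independence.

\begin{example}\label{ex:triangle}
Take six observed continuous variables $Z_1,Z_2,Z_3,X_1,X_2,X_3$ in the unrestricted setting, with $Z_j\to X_i$ whenever $i\ne j$. By Corollary~\ref{cor:ancestors}(i) and Finner's inequality \cite{Finner1992}, every law in $\mathcal{P}^*$ satisfies
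\[
\pr(X_1\in E_1,X_2\in E_2,X_3\in E_3)^2\le\pr(X_1\in E_1)\,\pr(X_2\in E_2)\,\pr(X_3\in E_3).
\]
Under $Q$, let the $X_i$ share their first binary digit, with all digits of all variables otherwise independent and fair. No two of the $X_i$ can be d-separated in $G^*$, so $Q$ satisfies every conditional independence implied by $G^*$. However, with $E_i=[0,1/2)$ the inequality reads $1/4\le1/8$. Hence a sequence of valid tests rejects $Q$ with probability tending to one.
\end{example}

Discrete variables restore some testability, and there is again a simple rule.

\begin{corollary}\label{cor:mixed}
In the unrestricted setting with no hidden vertices, $G$ is untestable if and only if the vertices that have no continuous parent are pairwise adjacent.
\end{corollary}

\subsection{Proof ideas of Theorems~\ref{thm:closure} and \ref{thm:test}}

To imitate a general system by an ordinary one, we first compress each $W_v$ to one of finitely many labels. We work backwards through the graph, so that each label retains what the children need. We then write the label into the fine structure of $X_v$ with a randomly chosen code. Rough children know the code and read the label. Smooth children barely notice the change. The statistician does not know the code, and with high probability never sees the same part of it used twice.

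The converse requires that no other limits can occur. The difficulty is that the hidden states have no compactness, and weak limits need not preserve conditional independence. We remove the smooth edges by a change of measure, and treat the resulting likelihood ratios as further outputs. Every output is then a function of a known subset of independent noise variables. Replicating each noise variable gives an exchangeable array, and exchangeability does survive weak limits. The Aldous--Hoover theorem represents the limit using one new noise variable for every \emph{set} of vertices. We assign this variable to the last vertex in the set. This assignment respects the graph, and it preserves the conditional expectations that encode (A1).

\section{Inference for Causal Effects}\label{sec:effects}

\subsection{Honest confidence sets}

The identified set of the effect in $G^*$ is $\Theta^*(Q)=\{\theta:(Q,\theta)\in\mathcal{J}\}$. It can be large even when the effect is identified in $G$.

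\begin{theorem}\label{thm:conf}\leavevmode
\begin{enumerate}[(i)]
\item If $C_n$ is honest, then $\pr_Q(\theta\in C_n)\ge1-\alpha$ for every $Q\in\mathcal{E}_0$ and every $\theta\in\Theta^*(Q)$.
\item There are honest confidence sets $C_n$ such that, for every $Q\in\mathcal{P}^*$, $C_n\to\Theta^*(Q)$ almost surely in the Hausdorff metric.
\end{enumerate}
\end{theorem}

Part (i) holds at every $Q$, however regular it may be. An honest interval contains both extreme points of $\Theta^*(Q)$ with probability at least $1-2\alpha$, at every sample size. Thus sharp bounds derived for unmeasured confounding are also the limits of honest inference when a continuous confounder is measured but its outgoing edges are rough.

\subsection{A complete criterion for estimability}

Let $\Lambda(v)$ consist of $v$ and all vertices with a directed path of rough edges to $v$. Define a mixed graph $\Gamma$ on $O$ by
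\[
u\to v\ \text{ if $u\in\sm(t)$ for some $t\in\Lambda(v)$},\qquad
u\leftrightarrow v\ \text{ if $\Lambda(u)\cap\Lambda(v)\ne\emptyset$}.
\]
This is the latent projection of $G^*$. The \emph{districts} of a set $F\subseteq O$ are its connected components under the bidirected edges within $F$. Let $D$ be the set of vertices with a directed path in $\Gamma$ to $Y$ that avoids $A$, so $Y\subseteq D\subseteq O\setminus A$. Adapting the terminology of \cite{Shpitser2006}, we call $(S,F)$ a \emph{hedge} if
\begin{itemize}
\item $S$ is a district of $D$, and $S\subsetneq F\subseteq O$;
\item $F$ is a single district;
\item every vertex of $F\setminus S$ has a child in $F$, in the graph $\Gamma$.
\end{itemize}
Hedges can be found in polynomial time. For each district $S$ of $D$, start with $F=O$. Repeatedly delete a vertex of $F\setminus S$ that has no child in $F$, or replace $F$ by its district containing $S$. Neither step removes a vertex of a hedge for $S$, and if the process stops before reaching $S$ then it has found a hedge. This is the ID algorithm applied to $G^*$.

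\begin{theorem}[Estimability]\label{thm:id}
Suppose that $\eta_v>0$ for all $v\in O$.
\begin{enumerate}[(i)]
\item If $\Gamma$ has no hedge, then $\mathcal{R}_n(h)\to0$ for every continuous $h$. For Lipschitz $h$,
\[
\mathcal{R}_n(h)=O\big(n^{-\beta^2/\{(\beta+d)(2\beta+d)\}}\big).
\]
If no smooth edge leaves a continuous vertex, then $\mathcal{R}_n(h)=O(n^{-1/2})$ whenever $h$ is the indicator of a union of cells of a fixed level.
\item If $\Gamma$ has a hedge, then $\inf_n\mathcal{R}_n(h)>0$ for $h(x_Y)=\cos(2\pi\sum_{v\in Y}x_v)$, where first coordinates are used for vector-valued variables.
\end{enumerate}
\end{theorem}

Whether an interventional distribution is estimable therefore depends only on the labelled graph. The dimensions, the numbers of categories and the values of $L$, $\beta$ and $\eta_v$ play no part.

\section{Examples}\label{sec:examples}

In these examples the treatment $A$ and the outcome $Y$ are single binary variables, and we identify vertices with their variables.

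\begin{example}[Back-door adjustment]
Let $Z$ be continuous, with $Z\to A$, $Z\to Y$ and $A\to Y$. If both edges from $Z$ are rough, then $A\leftrightarrow Y$ in $\Gamma$ and $(\{Y\},\{A,Y\})$ is a hedge. This is the phenomenon of \cite{Robins1997}. If either edge is smooth, there is no hedge.

Theorem~\ref{thm:conf} quantifies the loss in the rough case. Take $\eta_A=2e$ with $0<e<1/2$, and $\eta_Z=\eta_Y=0$. Let $Q=\lambda$ and $\theta=\E\{Y\mid\mathrm{do}(A=1)\}$. The back-door formula gives $\theta=1/2$, but
\[
\Theta^*(Q)=\Big[\frac1{4(1-e)},\ 1-\frac1{4(1-e)}\Big].
\]
Indeed, $\theta=\E\{AY/\pr(A=1\mid W_Z)\}\ge1/\{4(1-e)\}$, and the same bound holds for $1-\theta$. To attain a value $\theta$ in the interval, let $H_Z$ be Bernoulli$(\theta)$ and independent of $Z$. Treat with probability $1/(4\theta)$ if $H_Z=1$ and $1/\{4(1-\theta)\}$ otherwise. Let $Y=H_Z$ for the treated, and let $Y$ be a fair coin for the untreated. The interval is a sensitivity bound of the type in \cite{Masten2018}.
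\end{example}

\begin{example}[Front-door adjustment]
Let $A\to Z\to Y$ with $Z$ continuous, and let $A$ and $Y$ have a hidden common parent. The effect is identified in $G$. If $Z\to Y$ is rough, then $\Gamma$ contains both $A\to Y$ and $A\leftrightarrow Y$, so the effect is not estimable. If $Z\to Y$ is smooth, there is no hedge.
\end{example}

\begin{example}[Two confounders]
Let $A\to Y$, and let $Z_1$ and $Z_2$ be continuous parents of both $A$ and $Y$. Suppose that $Z_1\to A$ and $Z_2\to Y$ are smooth, while $Z_1\to Y$ and $Z_2\to A$ are rough. Then neither the propensity score nor the outcome regression need be smooth. The edges of $\Gamma$ are
\[
Z_1\to A\to Y\leftarrow Z_2,\qquad Z_1\leftrightarrow Y,\qquad Z_2\leftrightarrow A.
\]
Here $D=\{Z_2,Y\}$ and there is no hedge, so the effect is estimable. Now give $Z_1$ and $Z_2$ a hidden common parent. The back-door formula is unchanged, but $(\{Z_2,Y\},\{Z_2,A,Y\})$ becomes a hedge and the effect is no longer estimable.
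\end{example}

\section{Discussion}\label{sec:discussion}

A causal graph records which direct effects are absent. Our results show that, for inference from a sample, it should also record which of the remaining effects are smooth. Once this is done, the existing tools apply: d-separation, inequality constraints, the ID algorithm and sharp bounds give the right answers when they are applied to $G^*$.

Some questions are left open. Condition (A1) is one form of regularity, and others, such as additive noise or shape constraints, may lead to different closures. Our procedures optimise over $\mathcal{P}^*$, and we make no claim that they can be computed efficiently. The exponent in Theorem~\ref{thm:id}(i) is not claimed to be optimal. It would be interesting to know whether minimax rates can also be read from the labelled graph.

\appendix

\section{Proofs of Theorems~\ref{thm:closure}, \ref{thm:test} and \ref{thm:conf}}

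The proofs rest on Lemmas~\ref{lem:hiding} and \ref{lem:compact} in Section~\ref{sec:aux}. Throughout the appendices we use a standard coupling. Two processes generated vertex by vertex can be coupled maximally at each step. The probability that they ever differ is then at most the sum of the expected total variation distances between their conditional laws. In particular, changing each kernel by at most $\delta$ changes the joint law by at most $N\delta$.

\subsection{Proofs of the theorems}

\paragraph{Theorem~\ref{thm:closure}.}
Compactness is Lemma~\ref{lem:compact}. Given a system $\M$ and a level $m$, Lemma~\ref{lem:hiding}(i) gives ordinary systems $\M_b$ with
\begin{equation}\label{eq:close}
\|P_{\M_b}-P_\M\|_m\le\delta_m,\qquad|\theta(\M_b)-\theta(\M)|\le\osc_m(h)+2\|h\|_\infty\delta_m,
\end{equation}
where $\delta_m\to0$. Letting $m\to\infty$ proves density.

\paragraph{Part (i) of Theorems~\ref{thm:test} and \ref{thm:conf}.}
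Let $(Q,\theta)\in\mathcal{J}$ with $Q\in\mathcal{E}_0$. Fix $n$, $\epsilon>0$ and an event $E$ determined by the sample and any external randomisation. We claim that some ordinary system $\M'$ has
\begin{equation}\label{eq:transfer}
|\theta(\M')-\theta|\le\epsilon\qquad\text{and}\qquad\pr_{\M'}(E)\ge\pr_Q(E)-\epsilon.
\end{equation}
Apply Lemma~\ref{lem:hiding} to a system giving $(Q,\theta)$. By martingale convergence, the cell averages $Q^{[m]}$ tend to $Q$ in total variation. Hence, for large $m$, Lemma~\ref{lem:hiding}(ii) gives $\int\pr_{\M_b}(E)\,db\ge\pr_Q(E)-\epsilon$. So some $b$ satisfies the second inequality in \eqref{eq:transfer}, and the first follows from \eqref{eq:close}.

Taking $E=\{\psi_n=1\}$ and letting $\epsilon\downarrow0$ proves Theorem~\ref{thm:test}(i). Now take $E=\{\mathrm{dist}(\theta,C_n)>\epsilon\}$. On this event $\theta(\M')\notin C_n$, so honesty gives $\pr_Q(E)\le\alpha+\epsilon$. Since $C_n$ is closed, letting $\epsilon\downarrow0$ proves Theorem~\ref{thm:conf}(i).

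\paragraph{Part (ii) of Theorems~\ref{thm:test} and \ref{thm:conf}.}
Given compactness, we can use neighbourhoods of the empirical measure $\hat P_n$, as in \cite{Donoho1988}. Let $d_W$ be the 1-Wasserstein distance for the $\ell_\infty$ metric, in which $\X$ has diameter at most one. It metrises weak convergence. If there are $N_m$ cells of level $m$, then
\begin{equation}\label{eq:empirical}
\E_P\|\hat P_n-P\|_m\le\sqrt{N_m/n}
\end{equation}
by the Cauchy--Schwarz inequality. Also $d_W(P,Q)\le2^{-m}+\|P-Q\|_m$. Therefore $e_n:=\sup_P\E_Pd_W(\hat P_n,P)\to0$, where the supremum is over all distributions on $\X$. The bounded differences inequality gives $\pr_P\{d_W(\hat P_n,P)\ge e_n+t\}\le\exp(-2nt^2)$. With
\[
r_n=e_n+\sqrt{\log(1/\alpha)/(2n)}+n^{-1/4},
\]
it follows that, for every $P$,
\begin{equation}\label{eq:radius}
\pr_P\{d_W(\hat P_n,P)>r_n\}\le\alpha\exp(-2\sqrt n).
\end{equation}

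Let $\psi_n$ reject when $d_W(\hat P_n,\mathcal{P}^*)>r_n$. This test is valid by \eqref{eq:radius}. If $Q\notin\mathcal{P}^*$, then $\gamma=d_W(Q,\mathcal{P}^*)>0$ by compactness. Acceptance implies $d_W(\hat P_n,Q)\ge\gamma-r_n$. Once $2r_n<\gamma$, this has probability at most $\exp\{-2n(\gamma-2r_n)^2\}$.

Finally, let
\[
C_n=\{\theta:(P,\theta)\in\mathcal{J}\text{ for some $P$ with }d_W(\hat P_n,P)\le r_n\}.
\]
By compactness this set is closed, and $\{\mathrm{dist}(t,C_n)\le\epsilon\}$ is a closed set of samples for all $t$ and $\epsilon$. It is honest by \eqref{eq:radius}. Under $Q\in\mathcal{P}^*$, the Borel--Cantelli lemma shows that almost surely, for all large $n$,
\[
\Theta^*(Q)\subseteq C_n\subseteq\{\theta:(P,\theta)\in\mathcal{J}\text{ for some $P$ with }d_W(P,Q)\le2r_n\}.
\]
The sets on the right converge to $\Theta^*(Q)$ because $\mathcal{J}$ is compact.\qed

\subsection{Auxiliary lemmas}\label{sec:aux}

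Let $P^{[m]}$ be the law that gives each cell of level $m$ the same mass as $P$ and is uniform within each cell.

\begin{lemma}\label{lem:hiding}
Let $\M$ be a system, let $m,n\ge1$, and put $\delta_m=N\{\omega(2^{-m})+3\cdot2^{-m}\}$. There are ordinary systems $\M_b$, indexed measurably by $b$ in a unit cube, with the following properties.
\begin{enumerate}[(i)]
\item For every $b$, the laws of $X$ under $\M_b$ and $\M$ are within $\delta_m$ in $\|\cdot\|_m$. The same holds under $\mathrm{do}(a)$.
\item $\tv{\int P_{\M_b}^{\,n}\,db-(P_\M^{[m]})^n}\le n\delta_m+2^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\epsilon=2^{-m}$. All cells in this proof have level $m$. Let $\mu$ be the average of the laws of $(W_v)_{v\in V}$ with and without the intervention.

\emph{Step 1: finite labels.}
For $v=N,\dots,1$ we choose a finite measurable partition $\mathcal{T}_v$ of $\mathcal{W}_v$, whose elements we call labels. We take $\mathcal{T}_v$ to be the common refinement of the partition by the cell of $X_v$ and the partitions requested by the rough children of $v$. Thus every label lies over one cell. For a discrete vertex, the labels are just the values of $X_v$.

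Once $\mathcal{T}_v$ is fixed, $v$ makes its requests as follows. Given finite partitions of $\mathcal{W}_u$ for $u\in\ro(v)$, let $[w]$ be the element of their product containing $w$. Define
\[
\tilde K_v(t\mid[w],s)=\E_\mu\{K_v(t\mid W_{\ro(v)},s)\mid W_{\ro(v)}\in[w]\},\qquad t\in\mathcal{T}_v,
\]
using $\nu_v(t)$ if the conditioning event is null. The averaging does not depend on $s$, so $\tilde K_v$ satisfies (A1), and $\tilde K_v\ge\eta_v\nu_v$. Let
\[
e_v(w)=\sup_s\ \frac12\sum_{t\in\mathcal{T}_v}|\tilde K_v(t\mid[w],s)-K_v(t\mid w,s)|.
\]
Refine the partitions along sequences that generate the Borel $\sigma$-algebras. For fixed $s$ and $t$, the difference inside the sum tends to zero in $L^1(\mu)$ by martingale convergence. By (A1), the supremum over $s$ is within $2\omega(\delta)$ of the maximum over a finite $\delta$-net. Hence $\E_\mu e_v\to0$. The vertex $v$ requests partitions for which $\E_\mu e_v\le\epsilon$. Then $\E e_v\le2\epsilon$ both with and without the intervention, and $\tilde K_v$ depends on the rough parents only through their labels.

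Let $\nu_v^\circ$ divide the mass $\lambda_v(c)$ of each cell $c$ equally among the labels over $c$. On $\mathcal{T}_v$, put
\[
\nu_v'=(1-\epsilon)\nu_v+\epsilon\nu_v^\circ,\qquad K_v'=\tilde K_v+\eta_v(\nu_v'-\nu_v).
\]
Then $\nu_v'$ is positive and gives total mass $\lambda_v(c)$ to the labels over $c$. The kernel $K_v'$ satisfies (A1), is at least $\eta_v\nu_v'$, and is within $\epsilon$ of $\tilde K_v$.

\emph{Step 2: a coupling.}
A \emph{labelled process} draws, in order, a label $T_v\sim K_v'(\cdot\mid T_{\ro(v)},\tilde X_{\sm(v)})$ and then a point $\tilde X_v$ in the cell of $T_v$. The point is a function of $T_v$ and of a fresh random variable $\xi_v$. Couple any such process with $\M$, coupling $T_v$ maximally with the label of $W_v$ at each step. Suppose the labels agree before $v$. Then the smooth inputs to $v$ lie in the same cells, so the conditional probability of disagreement at $v$ is at most
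\[
e_v(W_{\ro(v)})+\omega(\epsilon)+\epsilon.
\]
Hence all labels agree with probability at least $1-\delta_m$, with or without the intervention.

Let $P'$ be the law of $\tilde X$ when $\tilde X_v$ is uniform on the cell of $T_v$, with $\xi_v$ its relative position in the cell. In the coupling, the conditional law of $W_v$ given the past does not involve the $\xi_u$, so $(W_v)_v$ is independent of $(\xi_v)_v$. Moving each $X_v$ to relative position $\xi_v$ in its own cell therefore gives a vector with law $P_\M^{[m]}$. This vector equals $\tilde X$ when all labels agree. Thus
\begin{equation}\label{eq:aux}
\big\|P'-P_\M^{[m]}\big\|_{\mathrm{TV}}\le\delta_m.
\end{equation}

\emph{Step 3: random codes.}
Fix an integer $r\ge Nn^2/\epsilon$. For each continuous $v$, cut every cell $c$ into $r$ equal slabs along the first coordinate. Rescale this coordinate to $[0,1)$ within each slab. Partition $[0,1)$ into intervals $I_t$ of length $\nu_v'(t)/\lambda_v(c)$, one for each label $t$ over $c$. The index $b$ consists of shifts $b_{v,j}\in[0,1)$ for $j=1,\dots,r$. A point in the $j$th slab of $c$ is given the label $t$ if its rescaled coordinate lies in $I_t+b_{v,j}$ modulo one. The set of points with label $t$ has $\lambda_v$-measure $\nu_v'(t)$.

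Define $\M_b$ as follows. Each vertex draws $T_v$ from $K_v'$. A hidden vertex takes $H_v=T_v$, and a discrete vertex takes the value given by $T_v$. A continuous vertex draws $X_v$ uniformly from the points with label $T_v$. In every case $T_v$ is a function of the state, so rough children can read it. Condition (A1) is inherited from $K_v'$. For observed $v$, the conditional density of $X_v$ on the points with label $t$ is $K_v'(t\mid\cdot)/\nu_v'(t)$, which is bounded and at least $\eta_v$. Hence $\M_b$ is an ordinary system. It is also a labelled process, which proves (i).

For (ii), draw $b$ uniformly and generate $n$ observations from $\M_b$. A continuous value is generated from its label in three stages. Choose a slab index $j$ uniformly, take the rescaled coordinate uniformly in $I_{T_v}+b_{v,j}$, and take the other coordinates uniformly. The slab indices can all be drawn in advance. With probability at least $1-Nn^2/r\ge1-\epsilon$, no vertex uses the same index in two observations. Condition on such a choice of indices. Each shift is then used at most once, so each point is uniform on its slab given everything generated before it. This is also the conditional law of a sample from $P'$ given the same indices. Hence $\int P_{\M_b}^{\,n}\,db$ is within $\epsilon$ of $(P')^n$, and \eqref{eq:aux} completes the proof.
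\end{proof}

\begin{lemma}\label{lem:compact}
Every sequence of systems $\M^k$ has a subsequence along which $P_{\M^k}\to P_{\bar\M}$ weakly and $\theta(\M^k)\to\theta(\bar\M)$, for some system $\bar\M$.
\end{lemma}

\begin{proof}
\emph{Step 1: removing the smooth edges.}
We describe a construction for one system and suppress $k$. By (A2), we can write $K_v=\eta_v\nu_v+(1-\eta_v)J_v$ for a Markov kernel $J_v$. This kernel satisfies (A1) with $\omega_v=\omega/(1-\eta_v)$ in place of $\omega$. The system can be run by first choosing a set $R$ of \emph{reset} vertices, which contains each $v$ independently with probability $\eta_v$. Reset vertices draw from $\nu_v$, and the others draw from $J_v$.

Fix a dense sequence $(s_{v,j})_{j\ge1}$ in $\X_{\sm(v)}$, the same for all $k$, and put
\[
\mu_v(\cdot\mid w)=\sum_{j\ge1}2^{-j}J_v(\cdot\mid w,s_{v,j}).
\]
Let $\rho_{v,j}(\cdot,w)\in[0,2^j]$ be a jointly measurable density of $J_v(\cdot\mid w,s_{v,j})$ with respect to $\mu_v(\cdot\mid w)$. Let $U_1,\dots,U_N$ be independent and uniform on $[0,1]$. Choose measurable maps with $g_v(U_v)\sim\nu_v$ and $f_v(U_v,w)\sim\mu_v(\cdot\mid w)$. For each $R\subseteq V$, define recursively
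\[
\begin{array}{llll}
W_v^R=g_v(U_v),&\rho_{v,j}^R=1,&\Lambda_R(v)=\{v\}&\text{if }v\in R,\\[3pt]
W_v^R=f_v(U_v,W^R_{\ro(v)}),&\rho_{v,j}^R=\rho_{v,j}(W_v^R,W^R_{\ro(v)}),&\Lambda_R(v)=\{v\}\cup\bigcup_{u\in\ro(v)}\Lambda_R(u)&\text{if }v\notin R.
\end{array}
\]
Let $X_v^R$ be the first component of $W_v^R$. Then $Z_v^R=(X_v^R,(\rho^R_{v,j})_{j\ge1})$ takes values in a compact metrisable space that does not depend on $k$. By induction, $Z_v^R$ is a function of $U_{\Lambda_R(v)}$. Moreover, neither $Z_v^R$ nor $\Lambda_R(v)$ changes if $R$ is replaced by $R\cap\Lambda_R(v)$. We have
\begin{enumerate}[(a)]
\item $X_v^R\sim\lambda_v$ and $\rho_{v,j}^R=1$ if $v\in R$;
\item $\E(\rho^R_{v,j}\mid U_1,\dots,U_{v-1})=1$;
\item $\E(|\rho^R_{v,j}-\rho^R_{v,l}|\mid U_1,\dots,U_{v-1})\le2\omega_v(\|s_{v,j}-s_{v,l}\|_\infty)$ if $s_{v,j}\sim s_{v,l}$.
\end{enumerate}

\emph{Step 2: the limiting system.}
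Apply Lemma~\ref{lem:array} below to the variables $Z_v^R$, indexed by the finitely many pairs $(v,R\cap\Lambda_R(v))$. We obtain a subsequence and limits $\bar Z_v^R=(\bar X_v^R,(\bar\rho_{v,j}^R)_j)$, which are functions of $U_{\Lambda_R(v)}$. Properties (a)--(c) concern the laws of conditional expectations of continuous functions, so they also hold for the limits.

Since $\Lambda_R(v)\subseteq\{1,\dots,v\}$, the conditional expectations in (b) and (c) are integrals over $u_v$. On the null set of $u_{\Lambda_R(v)\setminus\{v\}}$ where any of them fails, redefine all the $\bar\rho_{v,j}^R$ to be one. The measures $\bar\rho_{v,j}^R\,du_v$, associated with the points $s_{v,j}$, then extend by continuity in total variation to a Markov kernel
\[
\pi_v^R(du_v\mid u_{\Lambda_R(v)\setminus\{v\}},s),\qquad s\in\X_{\sm(v)}.
\]
This kernel satisfies (A1) with modulus $\omega_v$.

In the system $\bar\M$, the variable $H_v$ is a record $(R\cap\Lambda_R(v),u_{\Lambda_R(v)})$, and $X_v=\bar X_v^R(u_{\Lambda_R(v)})$. With probability $\eta_v$ the vertex is reset: it draws $u_v$ uniformly and takes the record $(\{v\},u_v)$. Call the resulting law of its state $\bar\nu_v$. Otherwise it merges the records of its rough parents, which determine $R\cap\Lambda_R(v)$ and $u_{\Lambda_R(v)\setminus\{v\}}$, and draws $u_v$ from $\pi_v^R$. If those records do not come from a common pair $(R,u)$, it draws from $\bar\nu_v$ instead. This last case never occurs when the system is run. Condition (A2) holds by (a), and (A1) holds because $(1-\eta_v)\omega_v=\omega$.

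\emph{Step 3: convergence.}
Fix $\delta>0$. Choose finite continuous partitions of unity $(\chi_{v,j})_j$ on $\X_{\sm(v)}$ such that $\chi_{v,j}(s)>0$ only if $s\sim s_{v,j}$ and $\|s-s_{v,j}\|_\infty\le\delta$. In each $\M^k$ and in $\bar\M$, replace $K_v(\cdot\mid w,s)$ by $\sum_j\chi_{v,j}(s)K_v(\cdot\mid w,s_{v,j})$. This changes the law of $X$ by at most $N\omega(\delta)$, with or without the intervention.

Let $\varphi$ be continuous on $\X$. Conditioning on $R$ and changing measure shows that, in the modified $\M^k$,
\[
\E\varphi(X)=\sum_{R\subseteq V}\ \prod_{v\in R}\eta_v\prod_{v\notin R}(1-\eta_v)\
\E\Big[\varphi(X^R)\prod_{v\in V}\sum_j\chi_{v,j}(X^R_{\sm(v)})\,\rho^R_{v,j}\Big].
\]
The same formula holds in the modified $\bar\M$ with $\bar Z$ in place of $Z$, because given $R$ the product over $v$ is the density of $(u_1,\dots,u_N)$. Under $\mathrm{do}(a)$, both formulas hold with $a_u$ in place of $X_u^R$ inside the $\chi_{v,j}$, for $u\in A$. In every case the integrand is a continuous function of $Z$, so the expectations converge along the subsequence. Letting $\delta\downarrow0$ gives the result.
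\end{proof}

The next lemma uses the Aldous--Hoover theorem in the following form \cite[Corollary~7.23]{Kallenberg2005}. Let $(Z_i)_{i\in\mathbb{N}^V}$ be an array with values in a standard Borel space. Suppose its law is invariant under separate permutations of each of the $N$ indices. Then, for some measurable $f$, it has the same law as the array with entries
\begin{equation}\label{eq:AH}
f\big((\xi_{I,i_I})_{I\subseteq V}\big),\qquad i\in\mathbb{N}^V,
\end{equation}
where the $\xi_{I,l}$, for $I\subseteq V$ and $l\in\mathbb{N}^I$, are independent and uniform on $[0,1]$.

\begin{lemma}\label{lem:array}
Let $U_1,\dots,U_N$ be independent and uniform on $[0,1]$. Fix sets $\Lambda_1,\dots,\Lambda_r\subseteq V$ and compact metric spaces $\mathcal{Z}_1,\dots,\mathcal{Z}_r$. Call a random element of $\prod_j\mathcal{Z}_j$ \emph{local} if its $j$th component is a measurable function of $U_{\Lambda_j}$ for every $j$. For every sequence $(Z^k)$ of local elements, there are a subsequence and a local $\bar Z$ such that
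\[
\E\{\varphi(Z^k)\mid U_1,\dots,U_v\}\to\E\{\varphi(\bar Z)\mid U_1,\dots,U_v\}
\]
in distribution, for every continuous real $\varphi$ and every $v=0,\dots,N$.
\end{lemma}

\begin{proof}
Take independent copies $U_{v,1},U_{v,2},\dots$ of each $U_v$. For $i\in\mathbb{N}^V$, let $Z_i^k$ be $Z^k$ evaluated at $(U_{v,i_v})_v$. These arrays take values in a compact metrisable space, so a subsequence converges in law. The limit $(Z_i)$ is separately exchangeable, and we take it to be of the form \eqref{eq:AH}.

We first remove $\xi_\emptyset$. Let $\Phi$ be a continuous function of finitely many entries. Let $\Phi'$ be the same function with all indices shifted by a large integer. Then $\Phi$ and $\Phi'$ are independent for every $k$, and hence in the limit. In the limit they are also conditionally i.i.d.\ given $\xi_\emptyset$. Therefore $\mathrm{var}\{\E(\Phi\mid\xi_\emptyset)\}=\mathrm{cov}(\Phi,\Phi')=0$. Countably many such $\Phi$ determine the law of the array. So we can fix a value of $\xi_\emptyset$ without changing this law.

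Let $\mathbf1=(1,\dots,1)$, and let $i$ equal $1$ on $\Lambda_j$ and $2$ elsewhere. The $j$th components of $Z_{\mathbf1}$ and $Z_i$ are almost surely equal, since this holds for every $k$. They are also conditionally i.i.d.\ given $(\xi_{I,\mathbf1})_{I\subseteq\Lambda_j}$. Hence the $j$th component of $Z_{\mathbf1}$ is almost surely a function of these variables. Now generate the block $(\xi_{I,\mathbf1}:\max I=v)$ from $U_v$ by an isomorphism of probability spaces, and put $\bar Z=Z_{\mathbf1}$. If $\emptyset\ne I\subseteq\Lambda_j$, then $\max I\in\Lambda_j$. So $\bar Z$ is local, after a change on a null set.

Finally, let $i(l)$ have its first $v$ coordinates equal to $1$ and the others equal to $l$. For each integer $p\ge1$,
\[
\E\big[\E\{\varphi(Z^k)\mid U_1,\dots,U_v\}^p\big]=\E\prod_{l=1}^p\varphi(Z^k_{i(l)})\ \to\ \E\prod_{l=1}^p\varphi(Z_{i(l)}).
\]
The entries $Z_{i(l)}$ share exactly the variables $\xi_{I,\mathbf1}$ with $\max I\le v$. These are the variables generated from $U_1,\dots,U_v$. So the limit is the $p$th moment of $\E\{\varphi(\bar Z)\mid U_1,\dots,U_v\}$. All the variables are uniformly bounded, so convergence of moments gives convergence in distribution.
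\end{proof}

\section{Proof of Theorem~\ref{thm:id}}

In this appendix, parents and children are taken in $\Gamma$ unless they are called smooth or rough. Constants $C$ depend only on $G$, the state spaces and the $\eta_v$.

\subsection{Proof of the theorem}

\paragraph{Part (i).}
Fix $m\ge k\ge1$. The sample has finitely many possible tables of counts over cells of level $m$. For each table, choose a system $\hat\M$ that minimises $\|P_{\hat\M}-\hat P_n\|_m$ to within $1/n$, and put $\hat\theta_n=\theta(\hat\M)$. By \eqref{eq:empirical} and the triangle inequality, $\E_\M\|P_{\hat\M}-P_\M\|_m\le C2^{md/2}n^{-1/2}$. Lemma~\ref{lem:stability} then gives
\[
\mathcal{R}_n(h)\le\osc_k(h)+C\|h\|_\infty\Big[\omega(2^{-k})+2^{kd}\big\{\omega(2^{-m})+2^{md/2}n^{-1/2}\big\}\Big].
\]
Take $2^m\asymp n^{1/(2\beta+d)}$ and $k=\lceil m\beta/(\beta+d)\rceil$. The square bracket is then of order $2^{-k\beta}$, which gives the first two claims. For the last claim the terms in $\omega$ are absent, and we take $m=k$ fixed with $\osc_k(h)=0$.

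\paragraph{Part (ii).}
We construct two systems with the same law $Q\in\mathcal{E}_0$ and with effects $\theta_1\ne\theta_2$. To see that this suffices, put $\Delta=|\theta_1-\theta_2|$. For any estimator, one of the events $\{|\hat\theta_n-\theta_j|\ge\Delta/2\}$ has probability at least $1/2$ under $Q$. By \eqref{eq:transfer}, some ordinary system has error at least $\Delta/3$ with probability at least $1/3$. Hence $\mathcal{R}_n(h)\ge\Delta/9$ for all $n$.

We use Lemma~\ref{lem:trig} and the terminology introduced before it. Write $e(t)=\exp(2\pi\mathrm{i}t)$. Call $\phi_v$ a \emph{phase at $v$} if $\phi_v-x_v$ is an integer combination of the variables at the parents of $v$.

Let $B\subseteq O$ be a single district, and choose a spanning tree of its bidirected edges. Give each tree edge $u\leftrightarrow v$ a new source, attached to a vertex of $\Lambda(u)\cap\Lambda(v)$. Count this source with a plus sign at one end and a minus sign at the other, and let $\sigma_v$ be the signed sum at $v$. A \emph{term on $B$}, with phases $\phi_v$ and weight $w>0$, adds
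\[
2(w/2)^{1/|B|}\cos\{2\pi(\phi_v+\sigma_v)\}
\]
to $g_v$ for every $v\in B$. Consider expanding a product of factors $1+g_v$ and integrating out the sources. If the term is selected at some but not all vertices of $B$, then some source appears in exactly one cosine, and the integral vanishes. If it is selected at every vertex of $B$, write each cosine as an average of two exponentials. Only the two products with all signs equal survive, so the contribution of the term is
\begin{equation}\label{eq:term}
w\cos\Big(2\pi\sum_{v\in B}\phi_v\Big).
\end{equation}

Now let $(S,F)$ be a hedge. Each $u\in D\setminus Y$ has a child in $D$; choose one and call it $\tau(u)$. For $v\in D$, define the phase $\ell_v=x_v-\sum_{u:\tau(u)=v}x_u$, and write $\ell_B=\sum_{v\in B}\ell_v$. Then $\ell_D=\sum_{v\in Y}x_v$. For small $\gamma>0$, put
\[
q_v=1+\gamma\cos(2\pi\ell_v)\ \text{ for }v\in D\setminus S,\qquad q_v=1\ \text{ for all other }v\in O,\qquad q=\prod_{v\in O}q_v.
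\]
Both systems start from $g_v=q_v-1$.

In the first system we add one term on $S$, with phases $\ell_v$ and weight $\epsilon$. By \eqref{eq:term}, the observed density is
\begin{equation}\label{eq:common}
q\,\{1+\epsilon\cos(2\pi\ell_S)\}.
\end{equation}
Since $S\subseteq D$, this is also the density of $X_D$ under $\mathrm{do}(a)$.

For the second system, expand $\prod_{v\in F\setminus S}q_v=\sum_jb_je(m_j)$. Here $b_j>0$, and each $m_j$ is an integer combination of the $\ell_v$ with $v\in(F\setminus S)\cap D$. Multiplying by $e(\ell_S)$ and taking real parts gives
\begin{equation}\label{eq:expand}
\cos(2\pi\ell_S)\prod_{v\in F\setminus S}q_v=\sum_jb_j\cos\{2\pi(\ell_S+m_j)\}.
\end{equation}
Every vertex of $F\setminus S$ has a child in $F$. Therefore $\ell_S+m_j-\sum_{v\in F}x_v$ is an integer combination of variables at vertices that have a child in $F$. Assign each such variable to one child in $F$. This writes $\ell_S+m_j=\sum_{v\in F}\phi_{v,j}$, where $\phi_{v,j}$ is a phase at $v$. For each $j$, add a term on $F$ with these phases, with weight $\epsilon b_j$, and with its own sources. At most one of these terms can be selected at every vertex of $F$. So by \eqref{eq:term} and \eqref{eq:expand}, the observed density is again \eqref{eq:common}.

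However, $F\not\subseteq D$, since $F$ is a single district that strictly contains the district $S$ of $D$. None of the terms on $F$ therefore survives in the product over $D$. Thus in the second system, the density of $X_D$ under $\mathrm{do}(a)$ is $q$.

The sources and degrees in these constructions do not depend on $\gamma$ and $\epsilon$. So Lemma~\ref{lem:trig} applies when $\gamma$ and $\epsilon$ are small. We obtain
\[
\theta_1-\theta_2=\epsilon\int\cos(2\pi\ell_D)\cos(2\pi\ell_S)\prod_{v\in D\setminus S}\{1+\gamma\cos(2\pi\ell_v)\}\,d\lambda.
\]
Expand the integrand into exponentials. All coefficients are positive, and each exponential integrates to zero or one. One of them is $e(-\ell_D)e(\ell_S)\prod_{v\in D\setminus S}e(\ell_v)=1$. Hence $\theta_1>\theta_2$.\qed

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:stability}
Suppose that $\eta=\min_{v\in O}\eta_v>0$ and that $\Gamma$ has no hedge. Let two systems have observed laws $P$ and $\tilde P$, and let $P_a$ and $\tilde P_a$ be their laws of $X_D$ under $\mathrm{do}(a)$. Then for $m\ge k\ge1$,
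\[
\|P_a-\tilde P_a\|_k\le C\Big[\omega(2^{-k})+2^{kd}\big\{\omega(2^{-m})+\|P-\tilde P\|_m\big\}\Big].
\]
If no smooth edge leaves a continuous vertex, the terms in $\omega$ may be omitted.
\end{lemma}

\begin{proof}
We define quantities for the first system, and use tildes for the second. Realise each $W_v$ as a measurable function of its inputs and an independent uniform variable $U_v$. For $x\in\X$, let $X_v(x)$ be the value generated at $v\in O$ when all smooth edges carry the coordinates of $x$. It depends only on $U_{\Lambda(v)}$ and on the coordinates of $x$ at the parents of $v$.

For $F\subseteq O$, define a law $P^F$ on $\X$ by drawing $x_{O\setminus F}$ uniformly and then generating $X_F$ under $\mathrm{do}(x_{O\setminus F})$. Thus $P^O=P$.

\emph{Step 1: recovering the districts of $D$.}
Let $p^F$ be the law of the level-$m$ cell in the same experiment, when the value on each smooth edge is rounded to the centre of its cell. By (A1), $p^F$ is within $N\omega(2^{-m})$ of the law of the cell under $P^F$. For a cell $c$ with centre $z$, put
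\[
q_F(c)=\pr\{X_v(z)\in c_v\text{ for all }v\in F\}.
\]
Following the vertices in order shows that $p^F(c)=q_F(c)\lambda(c_{O\setminus F})$. We consider the two ways of reducing $F$.

First, suppose that $v\in F$ has no child in $F$. Then $\sum_{c_v}q_F(c)=q_{F\setminus\{v\}}(c)$. So $p^{F\setminus\{v\}}$ is obtained from $p^F$ by redrawing $c_v$ uniformly. This cannot increase the distance between the two systems.

Second, let $F'$ be a district of $F$. Write $F_{\le v}$ and $F_{<v}$ for the vertices of $F$ up to $v$ and before $v$. Summing out the later coordinates in reverse order gives, for $v\in F$,
\[
p^F(c_v\mid c_{<v})=\frac{q_{F_{\le v}}(c)}{q_{F_{<v}}(c)}\ge\eta\lambda_v(c_v),
\]
where the inequality follows from (A2). For $v\notin F$, this conditional probability is $\lambda_v(c_v)$. The vertices of $F'$ and $F\setminus F'$ use disjoint sets of the $U_t$, so $q_B=q_{B\cap F'}\,q_{B\setminus F'}$ for every $B\subseteq F$. Consequently
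\[
p^{F'}(c)=\prod_{v\in F'}p^F(c_v\mid c_{<v})\prod_{v\in O\setminus F'}\lambda_v(c_v)\le\eta^{-N}p^F(c).
\]
Coupling vertex by vertex now gives
\[
\big\|p^{F'}-\tilde p^{F'}\big\|_{\mathrm{TV}}\le\eta^{-N}\sum_{v\in F'}\E_{p^F}\tv{p^F(\cdot\mid c_{<v})-\tilde p^F(\cdot\mid c_{<v})}\le2N\eta^{-N}\tv{p^F-\tilde p^F}.
\]
For the last step, each expectation is at most the distance between the two laws of $c_{\le v}$ plus the distance between the two laws of $c_{<v}$.

Since there is no hedge, every district $S$ of $D$ is reached from $O$ by at most $N$ such reductions. Therefore
\begin{equation}\label{eq:district}
\|P^S-\tilde P^S\|_k\le\|P^S-\tilde P^S\|_m\le C\{\omega(2^{-m})+\|P-\tilde P\|_m\}.
\end{equation}

\emph{Step 2: combining the districts.}
The sets $\Lambda(S)=\bigcup_{v\in S}\Lambda(v)$, for the districts $S$ of $D$, are disjoint. They contain all their rough parents, and their smooth parents lie in $D\cup A$. Under $\mathrm{do}(a)$, these sets therefore generate $X_D$ on their own.

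Modify this process as follows. For each district $S$ and each $u\in(D\cup A)\setminus S$, the smooth edges from $u$ into $\Lambda(S)$ carry a common point, drawn uniformly from the level-$k$ cell of the value they would have carried. The relative positions of these points in their cells are independent over the pairs $(S,u)$. By (A1), the law of $X_D$ changes by at most $N\omega(2^{-k})$.

Let $c$ be a cell of level $k$ in $\X$ with $a\in c_A$. Run the vertices of $\Lambda(S)$ alone, with each outside input $u$ placed at its relative position in $c_u$. Let $E_S$ be the event that this run gives $X_S\in c_S$. In the modified process, the actual run agrees with these separate runs until the first vertex $v\in D$ with $X_v\notin c_v$. Hence $\{X_D\in c_D\}=\bigcap_SE_S$. The events $E_S$ are independent, so
\[
\pr(X_D\in c_D)=\prod_S\frac{P^S(c)}{\lambda(c_{O\setminus S})}.
\]
Each factor lies in $[0,1]$, and $\lambda(c_{O\setminus S})^{-1}\le C2^{kd}$. Fix $c$ outside $D$ and sum over $c_D$. This shows that the two modified processes are within $C2^{kd}\sum_S\|P^S-\tilde P^S\|_k$ in $\|\cdot\|_k$. The result now follows from \eqref{eq:district}. If no smooth edge leaves a continuous vertex, then neither the rounding nor the modification changes anything.
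\end{proof}

For the last lemma, $x_v$ denotes the first coordinate of the variable at $v$, viewed in $\R/\mathbb{Z}$. \emph{Sources} are finitely many independent uniform variables $\zeta_j\in\R/\mathbb{Z}$, each attached to a vertex of $G$. The \emph{arguments} of $v\in O$ are the $x_u$ at the parents of $v$ and the sources attached to $\Lambda(v)$. A real trigonometric polynomial $g_v$ in $x_v$ and the arguments of $v$ is \emph{admissible} if every monomial has frequency $\pm1$ in $x_v$. This ensures $\int g_v\,d\lambda_v=0$, whether $v$ is discrete or continuous. Write $\|g_v\|$ for the sum of the absolute values of the coefficients.

\begin{lemma}\label{lem:trig}
Fix the sources and an integer $p\ge1$. There is $\gamma_0>0$ with the following property. Let $g_v$, $v\in O$, be admissible, of degree at most $p$ in each variable, and with $\|g_v\|\le\gamma_0$. Then there is a system in which $X$ has density $\int\prod_{v\in O}(1+g_v)\,d\zeta$, and in which $X_D$ under $\mathrm{do}(a)$ has density $\int\prod_{v\in D}(1+g_v)\,d\zeta$ evaluated at $x_A=a$.
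\end{lemma}

\begin{proof}
For each $v\in O$ and each argument $y$ of $v$, choose a \emph{route}: a directed path of rough edges in $G$, possibly of length zero, that ends at $v$. If $y$ is a source, the route starts where $y$ is attached. If $y=x_u$, it starts at a vertex that has $u$ as a smooth parent. Routes exist by the definitions of $\Lambda(v)$ and $\Gamma$. Let $r$ be their total number.

Each vertex $t$ stores in $H_t$ one element of $\R/\mathbb{Z}$ for every route through $t$. This is the element stored at the previous vertex of the route, or $y$ itself at the first vertex, plus fresh noise with density
\[
z\mapsto1+\delta\sum_{j=1}^p\cos(2\pi jz).
\]
A source is drawn inside the kernel of the vertex to which it is attached, and is not itself stored. The noise has Fourier coefficient $\delta/2$ at each frequency $0<|j|\le p$. We can therefore divide each coefficient of $g_v$ by a suitable power of $\delta/2$ to obtain an admissible $\hat g_v$ with the following property: at the noisy arguments received by $v$, its average over the noise is $g_v$. The vertex $v$ draws $X_v$ from the density $1+\hat g_v$, evaluated at those noisy arguments.

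Choose $\delta\in(0,1/p)$ so that $r\pi p^2\delta\le L$ and $(1-p\delta)^r>\max_v\eta_v$. Shifting the noise by $z$ changes its law by at most $\pi p^2\delta|z|$ in total variation. Smooth inputs enter the kernels only through such shifts, so (A1) holds. Next choose $\gamma_0$ so small that $\|\hat g_v\|<1$ and $(1-p\delta)^r(1-\|\hat g_v\|)\ge\eta_v$ for all $v\in O$. Then (A2) holds with $\nu_v$ uniform on $\mathcal{W}_v$.

The joint density of $X$, the sources and the noise variables is $\prod_{v\in O}(1+\hat g_v)$ times the noise densities. Each noise variable appears in only one factor $1+\hat g_v$. Integrating out the noise and then the sources gives the first formula. Under $\mathrm{do}(a)$ the same holds with $a$ substituted in the arguments. The parents of $D$ lie in $D\cup A$, so we may integrate out the variables outside $D$ in reverse order. This gives the second formula.
\end{proof}

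\section{Proofs of the Corollaries}

By Theorem~\ref{thm:test}, a law $Q\in\mathcal{E}_0$ can be detected by valid tests exactly when $Q\notin\mathcal{P}^*$. So each corollary reduces to a statement about $\mathcal{P}^*$.

\subsection{Proof of Corollary~\ref{cor:dsep}}

Every system is a Bayesian network on $G^*$. So d-separation in $G^*$ implies the conditional independence throughout $\mathcal{P}^*$.

Suppose that d-separation fails. For binary variables on any DAG, Lebesgue-almost every choice of conditional probabilities gives a law whose only conditional independences are the d-separations \cite{Meek1995}. Take such a network on $G^*$, with all conditional probabilities within $\delta$ of $1/2$. Let $H_v$ be the bit at $v'$, and let $\beta_v$ be the bit at $v\in O$. For discrete $v$, put $X_v=\beta_v/\kappa_v$. For continuous $v$, let the first coordinate of $X_v$ be uniform on $[0,1/3]$ if $\beta_v=0$ and on $[2/3,1]$ if $\beta_v=1$, with the other coordinates uniform.

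Smooth children can read $\beta_v$ from $X_v$. Extend their kernels to $(1/3,2/3)$ by linear interpolation in each input, and treat unused discrete values as the bit $1$. The kernels are then Lipschitz with constant at most $6N\delta$, so (A1) holds for small $\delta$. The resulting law lies in $\mathcal{P}^*\cap\mathcal{E}_0$. Each $X_v$ is equivalent to $\beta_v$ together with independent noise, so this law violates the conditional independence.\qed

\subsection{Proof of Corollary~\ref{cor:ancestors}}

(i) Give each vertex $u$ an independent noise variable. In any system, $X_v$ is a function of the noise at the ancestors of $v$. Group the noise variables according to the set $B$ of observed descendants of $u$, and call each group $U_B$. This gives the stated form. Conversely, let a common ancestor of $B$ draw $U_B$, and let every vertex store in $H_v$ all that it draws or receives. Since all edges are rough, $v$ can then compute $f_v$.

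(ii) If $\mathcal{K}(G')\subseteq\mathcal{K}(G)$, then by (i) the model of $G'$ is contained in $\mathcal{P}^*$. Otherwise take $B\in\mathcal{K}(G')\setminus\mathcal{K}(G)$. In $G'$, let a common ancestor of $B$ draw a fair bit, which is copied by all of its descendants. Observed vertices carry it as the first binary digit of their first coordinate, and all other digits are independent and fair. This gives a law $Q\in\mathcal{E}_0$ in the model of $G'$.

Suppose that $Q$ had the form in (i). For each $B'\in\mathcal{K}(G)$, some $v\in B$ lies outside $B'$. The bit is almost surely a function of $X_v$, so it is almost surely unchanged when $U_{B'}$ is resampled. By the Efron--Stein inequality its variance is zero, which is a contradiction. Hence $Q\notin\mathcal{P}^*$.

(iii) Apply (ii) with $G'$ a complete DAG on $O$, whose model is $\mathcal{E}_0$.\qed

\subsection{Proof of Corollary~\ref{cor:mixed}}

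Let $t_1<\dots<t_r$ be the vertices with no continuous parent. Suppose that $t_i<t_j$ are not adjacent. In every system, $W_{t_j}$ is drawn using only $X_{\sm(t_j)}$, so $X_{t_i}\independent X_{t_j}\mid X_{\sm(t_j)}$. Some law in $\mathcal{E}_0$ violates this, and so $G$ is not untestable.

Now suppose that the $t_i$ are pairwise adjacent, and let $Q$ be any law. Let every other vertex choose one continuous parent. The chosen edges are rough, and they form a forest with trees $B_1,\dots,B_r$ rooted at $t_1,\dots,t_r$. If $t_i$ is discrete, then $B_i=\{t_i\}$. Let $t_i$ draw $X_{B_i}$ from its conditional law under $Q$ given $X_{B_1},\dots,X_{B_{i-1}}$, store it in $H_{t_i}$, and pass it down its tree. The conditioning values are available at $t_i$. Indeed, for $j<i$ the edge $t_j\to t_i$ carries $H_{t_j}$ if $t_j$ is continuous, and it carries $X_{t_j}=X_{B_j}$ otherwise. Hence $Q\in\mathcal{P}^*$.\qed

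\end{document}
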